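\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\theoremstyle{plain}
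\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Optimal depth bounds]{Optimal depth bounds for the local Langlands correspondence in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a tamely ramified connected reductive group over a local field of characteristic $p$.
We prove that an irreducible smooth representation $\pi$ of $G$ and its Genestier--Lafforgue parameter $\phi_\pi$ satisfy
$\depth(\phi_\pi)\le\depth(\pi)\le(1+\frac1p)\depth(\phi_\pi)$.
There is no restriction on $p$, and the constant $1+\frac1p$ is optimal for every $p$.
The main tool is a base change along wildly ramified extensions which keeps track of Moy--Prasad types.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field of residual characteristic $p$, and $G$ a connected reductive group over $F$ which splits over a tamely ramified extension.
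To each irreducible smooth representation $\pi$ of $G(F)$, a semisimple $L$-parameter $\phi_\pi$ was attached by Genestier--Lafforgue (\cite{GL}) when $F$ has characteristic $p$, and by Fargues--Scholze (\cite{FS}) in general.
The ramification of each object is measured by a rational number, its \textit{depth}.
It is defined by the Moy--Prasad filtrations for $\pi$, and by the upper ramification filtration for $\phi_\pi$.
The two depths are known to be equal for
\begin{itemize}
\item general linear groups (\cite{Yu,ABPS}),
\item $p$-adic unitary groups in $N$ variables with $p>N+1$, for the endoscopic correspondence (\cite{Oi1,Oi2}, building on \cite{GV}), and
\item all $G$ such that $p$ does not divide the order of the Weyl group (\cite{CF}).
\end{itemize}

For small $p$ the equality is false, already for $\SL_2$ (\cite{GR,ABPS,AMPS}).
In this range Yu's construction, on which \cite{CF} is based, does not give all supercuspidal representations, and little seems to be known for a general group.
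Representations of depth zero have tame parameters (\cite{DL}), and Gan--Harris--Sawin showed that certain supercuspidal representations have wildly ramified parameters (\cite{GHS}).

Our main result determines how far the equality can fail in positive characteristic.

\begin{thm}[Theorem \ref{thm:main} and Proposition \ref{prop:sharp}]\label{thm:intro}
Assume that $F$ has characteristic $p$.
For every tamely ramified connected reductive group $G$ over $F$ and every irreducible smooth representation $\pi$ of $G(F)$, we have
\[
\depth(\phi_\pi)\le\depth(\pi)\le\Bigl(1+\frac1p\Bigr)\depth(\phi_\pi).
\]
For every $p$, each of the two bounds is attained by a representation of positive depth.
\end{thm}

The theorem covers all inner forms, all isogeny classes and all primes, for example $E_8$ in characteristic $2$.
Its main content is the second inequality.
Tameness of $G$ cannot be dropped, even for tori (\cite{MiP}).
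For $p$-adic fields we obtain the inequalities only for split groups over sufficiently ramified fields (Corollary \ref{cor:padic}).

We never construct supercuspidal representations or compute their parameters.
Instead we compare the speeds at which the two depths change under wild base change.
Let $E/F$ be a totally ramified Galois extension of $p$-power degree, with largest upper break $b$ and Herbrand function $\Psi_{E/F}$.
A parameter of depth $s>b$ restricts to a parameter of depth $\Psi_{E/F}(s)$.
On the side of representations, we prove the following.

\begin{thm}[Theorem \ref{thm:wild}]\label{thm:intro2}
Assume that $F$ has characteristic $p$, that $G$ is split, and that $G_\der$ is simply connected.
If $b$ is at most a certain positive multiple of $\depth(\pi)$, then there is an irreducible smooth representation $\Pi$ of $G(E)$ such that $\phi_\Pi$ and $\phi_\pi$ have the same kernel on the wild inertia group of $E$, and
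\[
\depth(\Pi)\ge\Psi_{E/F}\bigl(\depth(\pi)-b/p\bigr).
\]
\end{thm}

There are two new ingredients.
\begin{description}
\item[Wild Shintani descent]
Kottwitz (\cite{Kot}) matched orbital integrals for unramified base change by solving Lang's equation (see \cite{ST} for positive characteristic).
We solve the same equation in a completion of an Artin--Schreier--Witt tower.
This matches Moy--Prasad types along ramified cyclic extensions of degree $p$.
\item[A bound for wild instability]
An element of the dual Lie algebra can become smaller over $E$.
For $\SL_p$, a matrix whose $p$-th power is a scalar becomes smaller when we subtract an approximate $p$-th root of that scalar.
We show that for every group the loss of depth is at most $b/p$.
\end{description}
The second inequality of Theorem \ref{thm:intro} is then obtained as follows.
\begin{enumerate}
\item A representation with tame parameter has depth zero.
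\item Hence the ratio $\depth(\pi)/\depth(\phi_\pi)$ is bounded. Otherwise Theorem \ref{thm:intro2} would kill the wild inertia of $\phi_\pi$ while keeping the depth of the representation positive.
\item If the ratio exceeds $1+\frac1p$, then Theorem \ref{thm:intro2} increases it by a definite amount. So its supremum is at most $1+\frac1p$.
\end{enumerate}
The idea of simplifying a parameter by successive cyclic base changes goes back to Henniart's work on $\GL_N$.
It was applied to general groups in \cite{Harris,BPHT}, under hypotheses on base change or on the twisted trace formula.
We need only a simple trace formula, and our results are unconditional.

In Section \ref{sec:pre} we collect the facts we use.
We construct cyclic lifts in Section \ref{sec:bc}, and estimate their depth in Section \ref{sec:wild}.
Theorem \ref{thm:intro} is proved in Section \ref{sec:depth}.

\medbreak
\noindent{\bfseries Notation.}\quad
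From now on $F=k(\!(t)\!)$, where $k$ is a finite field of characteristic $p$ with $q$ elements.
We write $\ord$ for the valuation on an algebraic closure of $F$ with $\ord(t)=1$, and $P_F\subset I_F\subset W_F$ for the wild inertia, inertia and Weil groups.
We fix an additive character $\psi$ of $F$ which is trivial on $t\cO_F$ but not on $\cO_F$.
Representations are smooth and complex unless otherwise stated.
Elements of Hecke algebras are regarded as measures.

\section{$L$-parameters, ramification, and Moy--Prasad types}\label{sec:pre}

\subsection{Genestier--Lafforgue parameters}
The parameters of \cite{GL} and \cite{FS} agree (\cite{LH1}), and are independent of the prime $\ell\neq p$ and of the isomorphism $\C\cong\overline{\Q}_\ell$ (\cite[Theorem 1.1]{Sch}).
As $G$ is tame, $\phi_\pi|_{P_F}$ is a homomorphism to $\widehat G$ with finite image.
We denote its kernel by $\cK(\pi)$, so that
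\[
\depth(\phi_\pi)=\inf\{s\ge0\mid I_F^{s+}\subset\cK(\pi)\}.
\]
We use the following properties.
\begin{description}
\item[(P1)] The map $\pi\mapsto\phi_\pi$ is compatible with isomorphisms of pairs $(F,G)$, products, parabolic induction, twists by characters of $(G/G_\der)(F)$, and homomorphisms inducing isomorphisms of adjoint groups. For tori and $\GL_N$ it is the usual semisimplified correspondence (\cite{GL}, \cite[Theorem I.9.6]{FS}). In particular $\cK(\pi)$ is constant on Bernstein components.
\item[(P2)] A cuspidal automorphic representation over a global function field, with central character of finite order, has a global parameter whose local semisimplifications are the parameters of its local components. At unramified places these are the Satake parameters (\cite{Laf,GL}).
\item[(P3)] For every $\ell\ne p$, the central idempotent cutting out the representations with tame parameter lies in the center of the category of smooth $\Z_\ell[\sqrt q]$-representations. Indeed, this category decomposes according to the connected components of the moduli space of parameters (\cite[Section IX.5]{FS}), and the tame locus is open and closed.
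\end{description}

\subsection{Ramification}\label{subsec:ram}
For a finite separable extension $E/F$ there is a number $d=d(E/F)$ such that $\tr_{E/F}$ maps $\{\ord\ge a\}$ onto $\{\ord\ge a+d\}$ for all $a\in\R$.
It is additive in towers, and zero for tame extensions.

We say that $E/F$ is \textit{totally wild} if it is Galois and totally ramified of $p$-power degree $e>1$.
For a uniformizer $\varpi$ of $E$ and $1\neq\sigma\in\Gal(E/F)$, put $\iota(\sigma)=\ord(\sigma\varpi/\varpi-1)$, and let $\iota_{\max}$ be the largest of these numbers.
The largest upper break $b\geq1$ and the Herbrand function satisfy
\[
d=\sum_{\sigma\ne1}\iota(\sigma),\qquad b=d+\iota_{\max},\qquad \Psi_{E/F}(u)=e(u-d)\quad(u\ge b).
\]
If $\phi_\pi$ is not tame, then $\cK(\pi)=P_E$ for a finite Galois extension $E/F$, which is totally wild over its maximal tame subextension.

\subsection{Moy--Prasad types}
We refer to \cite{MP1,MP2,Adl} for the facts recalled here.
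Let $E/F$ be a finite Galois extension, assumed to be tame unless $G$ is split.
Let $e$ be its ramification index, and put $d=d(E/F)$.
We index the filtrations of $G(E)$, $\g(E)$ and $\g^*(E)$ by means of $\ord$.
The depth of a representation $\Pi$ of $G(E)$, however, is taken with respect to the normalized valuation of $E$.
Thus $\depth(\Pi)/e$ is the least $a$ such that $\Pi^{G(E)_{y,a+}}\ne0$ for some point $y$ of the building $\cB(G,E)$.
It is rational, and is attained at a rational point.

For $X\in\g^*(E)$ we put
\[
|X|_y:=\inf\{a\mid X\in\g^*(E)_{y,-a}\},\qquad r_E(X):=\inf_{y\in\cB(G,E)}|X|_y .
\]
The function $y\mapsto|X|_y$ is continuous and convex.
If $X\in\g^*(F)$, every nonempty sublevel set therefore contains a point fixed by $\Gal(E/F)$.
Hence $r_E(X)=r_F(X)$ when $E/F$ is tame.

If $m>0$ and $|X|_x-d<2m$, then $Y\mapsto\psi(\tr_{E/F}\langle X,Y\rangle)$ defines a character $\psi_X$ of $G(E)_{x,m}/G(E)_{x,2m}\cong\g(E)_{x,m}/\g(E)_{x,2m}$.

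\begin{lem}\label{lem:type}
\begin{enumerate}
\item Let $\pi$ be irreducible of depth $r>0$ with $\pi^{G(F)_{x,r+}}\ne0$, and let $r/2<m<r$. Then $\pi$ contains $(G(F)_{x,m},\psi_X)$ for some $X$ with $|X|_x=r_F(X)=r$.
\item If an irreducible representation $\Pi$ of $G(E)$ contains $(G(E)_{x,m-d},\psi_X)$, then there is $X'\in\g^*(E)$ with $|X'-X|_x<m$ and $r_E(X')\le\depth(\Pi)/e+d$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As $G(F)_{x,m}/G(F)_{x,r+}$ is abelian, $\pi$ contains some $\psi_X$ with $|X|_x\le r$.
If $r_F(X)<r$, convexity gives points $y$ arbitrarily near $x$ with $|X|_y<r$.
For such a $y$ and for $a<r$ near $r$, the group $G(F)_{y,a+}$ lies in the kernel of $\psi_X$.
This contradicts $\depth(\pi)=r$.

(2) Put $a=\depth(\Pi)/e$.
As $\Pi$ is spanned by the fixed vectors of the groups $G(E)_{y,a+}$, the character $\psi_X$ is trivial on $G(E)_{x,m-d}\cap G(E)_{y,a+}$ for some $y$.
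So $X$ lies in the annihilator of $\g(E)_{x,m-d}\cap\g(E)_{y,a+}$, which is $\g^*(E)_{x,(-m)+}+\g^*(E)_{y,-a-d}$.
\end{proof}

When $G$ is split, we regard it as a group over $k$ with a split maximal torus $T$.
We identify the standard apartment with $X_*(T)\otimes\R$, whose origin $o$ corresponds to $G(\cO_F)$.

\section{Comparison of orbital integrals under cyclic base change}\label{sec:bc}

In this section $G$ is tame and \textit{quasi-trivial}, that is, $G_\der$ is simply connected and $G/G_\der$ is an induced torus.
Let $\chi\colon G\to\fc$ be the quotient by conjugation.
Let $F'/F$ be cyclic of prime degree $n$, with a generator $\sigma$ of its Galois group.
For $\delta\in G(F')$ put $\Nr\delta=\delta\sigma(\delta)\cdots\sigma^{n-1}(\delta)$ and $\chi'(\delta)=\chi(\Nr\delta)\in\fc(F)$.
We say that elements $f$ and $f'$ of the Hecke algebras of $G(F)$ and $G(F')$ \textit{match} if $\chi_*f=\chi'_*f'$.
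We say that two characters of compact open subgroups match if their idempotents do.

\subsection{Matching of types: tame case}

\begin{lem}\label{lem:tame}
If $F'/F$ is tame, $X\in\g^*(F)$, $m>0$ and $|X|_x<2m$, then $(G(F)_{x,m},\psi_X)$ and $(G(F')_{x,m},\psi_X)$ match.
If $G$ and $F'/F$ are unramified, the trivial characters of $G(\cO_F)$ and $G(\cO_{F'})$ match.
\end{lem}

\begin{proof}
Call the two groups $J\subset J'$.
Suppose that $F'/F$ is unramified.
Then $J$ and $J'$ are groups of rational points of a connected pro-algebraic group over $k$.
As in \cite{Kot}, we take $\sigma$ to be the Frobenius, write $\delta\in J'$ as $c^{-1}\sigma(c)$ by Lang's theorem, and put $\gamma=\sigma^n(c)c^{-1}=c(\Nr\delta)c^{-1}\in J$.
In each finite quotient this is Shintani's bijection from $\sigma$-conjugacy classes to conjugacy classes.
It preserves the orders of centralizers, and hence the Haar probability measures.
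Since $\chi(\gamma)=\chi'(\delta)$ and $\psi_X(\gamma)=\psi_X(\delta)$, the assertion follows.

If $F'/F$ is ramified, then $n\ne p$ and $J'$ is a pro-$p$ group.
By the Jordan decomposition and Sylow's theorem in the finite quotients of $J'\rtimes\langle\sigma\rangle$, the map $(h,\gamma_0)\mapsto\delta=h^{-1}\gamma_0\sigma(h)$ from $J'\times J$ to $J'$ preserves Haar probability measures.
We have $\Nr\delta=h^{-1}\gamma_0^nh$, and $\gamma_0\mapsto\gamma_0^n$ is a measure-preserving bijection of $J$.
We conclude as before.
\end{proof}

We are free to choose the generator $\sigma$, and we take the Frobenius when $F'/F$ is unramified.
The assertion on $G(\cO_F)$ will also be needed for other generators, and it holds for them by the following variant of the argument, also due to Kottwitz.
Let $\mathrm{Fr}$ be the Frobenius, and write $\sigma=\mathrm{Fr}^j$ and $aj-bn=1$ with positive integers $j,a,b$.
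To the commuting pair $(\delta\sigma,\mathrm{Fr}^n)$ we attach the commuting pair $((\delta\sigma)^a\mathrm{Fr}^{-bn},\Nr\delta)$, which generates the same group.
By Lang's theorem it is conjugate to $(\mathrm{Fr},\gamma)$ with $\gamma\in J$.
This is again a bijection of classes preserving centralizers.

\subsection{Matching of types: wild case}
Suppose that $F'/F$ is ramified of degree $p$ with break $b$, so that $d=d(F'/F)=b(1-1/p)$.
We first construct a substitute for the maximal unramified extension.

\begin{lem}\label{lem:ring}
There is a commutative $F'$-algebra $\cR$, complete for an additive $F$-norm $\ord_\cR$ with $\ord_\cR(yz)\ge\ord_\cR(y)+\ord_\cR(z)$, and an isometric automorphism $\sigma$ of $\cR$ extending that of $F'$, such that:
\begin{enumerate}
\item $\cR^\sigma=F$, and $\ord_\cR=\ord$ on $F$;
\item $\ord_\cR\ge\ord-pb$ on $F'$;
\item $\sigma-1$ has an $F$-linear right inverse $S$ with $\ord_\cR(Sy)\ge\ord_\cR(y)-b$.
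\end{enumerate}
\end{lem}

\begin{proof}
Write $F'=F(a_0)$ with $a_0^p=a_0+\alpha$, $\ord(\alpha)=-b$ and $\sigma a_0=a_0+1$.
Extend $a_0$ to a Witt vector $a=(a_0,a_1,\dots)$ with $(a_0^p,a_1^p,\dots)=a+[\alpha]$.
Then $F_\infty=F(a_0,a_1,\dots)$ is a $\Z_p$-extension of $F$, with topological generator $\sigma\colon a\mapsto a+1$.
It has the basis $a^{(m)}=\prod a_i^{m_i}$ ($m\ge0$), where $m=\sum m_ip^i$ is the expansion in base $p$.

Give $\alpha$ weight $1$ and $a_i$ weight $p^i$.
Let $A_m$ be the $\F_p$-span of the monomials in $\alpha,a_0,a_1,\dots$ of weight at most $m$.
As the Witt addition polynomials are isobaric, we have $a_i^p\in A_{p^i}$ and $\sigma a_i-a_i\in A_{p^i-1}$.
Hence $A_m$ is spanned by the $\alpha^ja^{(i)}$ with $i+j\le m$, and $(\sigma-1)A_m\subset A_{m-1}$.
It follows that $L=\bigoplus_{m\ge0}\cO_F\,t^{mb}a^{(m)}$ contains every $t^{mb}A_m$, and is a $\sigma$-stable ring.

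The coefficient of $a^{(m-1)}$ in $(\sigma-1)a^{(m)}$ lies in $\F_p$.
It is nonzero, since $\sigma-1$ is triangular and its kernel on $F_\infty$ is $F$.
So $\sigma-1$ maps $\bigoplus_{m\ge1}\cO_F\,t^{mb}a^{(m)}$ isomorphically onto $t^bL$.
We let $\cR$ be the completion of $F_\infty$ for the norm with unit ball $L$.
Then (1) and (3) hold.
Since $1,a_0,\dots,a_0^{p-1}$ have distinct nonpositive valuations modulo $\Z$, we get (2).
\end{proof}

\begin{prop}\label{prop:wildmatch}
Let $G$ be split and $X\in\g^*(F)$.
Suppose that $|X|_o\le R$, $m\le R$ and $2m>R+(2p+4)b$.
Then $(G(F)_{o,m},\psi_X)$ and $(G(F')_{o,m-d},\psi_X)$ match.
\end{prop}

\begin{proof}
Note that $m>(2p+4)b$.
We use the coordinates of the open cell, with values in $\g$.
They identify our two groups with lattices, and Haar measures with Haar measures.
The group law is $Z+Y+Q(Z,Y)$, where $Q$ is a power series over $k$ all of whose terms involve both $Z$ and $Y$.

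Let $\delta\in G(F')_{o,m-d}$ have coordinate $Y$, so that $\ord_\cR(Y)\ge m-(p+1)b>b$.
The map $Z\mapsto S(Y+Q(Z,Y))$ is a contraction of the ball $\ord_\cR(Z)\ge m-(p+2)b$.
Its fixed point $Z(Y)$ is the coordinate of an element $c\in G(\cR)$ with $\sigma(c)=c\delta$, and we have
\[
\ord_\cR\bigl(Z(Y_1)-Z(Y_2)\bigr)\ge\ord(Y_1-Y_2)-(p+1)b .
\]
The element $\gamma=\sigma^p(c)c^{-1}=c(\Nr\delta)c^{-1}$ is fixed by $\sigma$.
So it lies in $G(F)$, and $\chi(\gamma)=\chi'(\delta)$.
Its coordinate is $\tr Y+\epsilon(Y)$, where $\epsilon$ is a power series over $k$ in $Z(Y)$ and the $\sigma^iY$ with no terms of degree less than $2$.
Therefore
\[
\ord\bigl(\epsilon(Y_1)-\epsilon(Y_2)\bigr)\ge\ord(Y_1-Y_2)+m-(2p+3)b>\ord(Y_1-Y_2)+d .
\]
Taking $Y_2=0$ gives $\ord\epsilon(Y)\ge2m-(2p+4)b>R$, so that $\psi_X(\gamma)=\psi_X(\delta)$.

Choose $\beta\in F'$ with $\tr\beta=1$ and $\ord\beta\ge-d$.
Then $Y\mapsto Y+\beta\epsilon(Y)$ is an isometric bijection of $\g(F')_{o,m-d}$.
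The map $\delta\mapsto\gamma$ is its composite with the surjection $\tr\colon\g(F')_{o,m-d}\to\g(F)_{o,m}$.
Hence it preserves Haar probability measures.
\end{proof}

\subsection{Stable orbital integrals near the identity}
The next lemma replaces the theory of Shalika germs.

\begin{lem}\label{lem:germ}
Let $h\in C_c^\infty(G(F))$ satisfy $h(1)\ne0$, and let $T$ be an elliptic maximal torus.
The stable orbital integral of $h$ is nonzero at every regular $\gamma\in T(F)$ close enough to $1$.
\end{lem}

\begin{proof}
Let $A$ be the group of $F$-points of the maximal split central torus.
Let $I$ be an Iwahori subgroup, and $U\subset I$ an open subgroup under which $h$ is invariant by conjugation.
Put $Y=G(F)/AU$.
Up to a positive constant, the stable orbital integral is $\sum_j\sum_{y\in Y}h(y^{-1}j(\gamma)y)$, where $j$ runs over a fixed finite set of embeddings $T\to G$.
After applying an additive map $\C\to\Q$, we may assume that $h$ is $\Z$-valued and still $h(1)\ne0$.

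The $I$-orbits on $G(F)/AI$ have $p$-power cardinalities $q_w$ tending to infinity.
Their sum converges in $\Z_p$ to a positive integer multiple of the unit $\sum_{w\in W_{\mathrm{aff}}}q_w$.
So the cardinalities of the inverse images in $Y$ of larger and larger finite $I$-stable sets converge to some $\nu\ne0$ in $\Z_p$.

Fix $j$, and a regular topologically unipotent $\gamma_0\in j(T(F))\cap U$.
In characteristic $p$ the element $\gamma_0^{p^N}$ is again regular elliptic, so its fixed set $Y_N\subset Y$ is finite.
Every $\gamma_0$-orbit outside $Y_N$ has cardinality divisible by $p^N$.
Hence $\#Y_N\equiv\nu\bmod p^N$.
The function $y\mapsto h(y^{-1}j(\gamma)y)$ is $\gamma_0$-invariant, and equals $h(1)$ on $Y_N$ for $\gamma$ near $1$.
Thus each inner sum tends $p$-adically to $\nu h(1)\neq0$ as $\gamma\to1$.
\end{proof}

\subsection{Existence of lifts}

\begin{thm}\label{thm:lift}
Let $f$ and $f'$ match and be supported on compact subgroups, and suppose that $f$ is a self-adjoint idempotent.
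For every irreducible $\pi$ with $\pi(f)\ne0$, there is an irreducible representation $\Pi$ of $G(F')$ with $\Pi(f')\ne0$ and $\cK(\Pi)=\cK(\pi)\cap P_{F'}$.
\end{thm}

\begin{proof}
We use the simple trace formula of Deligne--Kazhdan, with a stabilizing function as in \cite{Lab}.

\textit{Step 1: globalization.}
The group $G$ descends to the henselization of $k(t)$.
So there are a global field $K$, a place $v$ with $K_v=F$, and a model $\G$ of $G$ over $K$, split by a Galois extension $K_1/K$ in which $v$ has only one extension and is tame.
Then $\G$ is quasi-trivial.
By the Grunwald--Wang theorem, there is a cyclic extension $K'/K$ of degree $n$, linearly disjoint from $K_1$, with $K'_v=F'$.
Put $L=K'K_1$, and fix two places $u,u'$ split completely in $L$.

Let $(\bH,\sigma)$ be either $(\G,1)$ or $(\mathrm{Res}_{K'/K}\G,\sigma)$.
By disjointness, both groups have the same lattice $X$ of $K$-rational characters, and the degree map $\bH(\A_K)\to\operatorname{Hom}(X,\R)$ is $\sigma$-invariant.
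Fix a cocompact lattice $\Xi$ in the id\`ele class group of the split center of $\G$, on which the degree is injective.

Let $\varphi=\bigotimes\varphi_w$ be a test measure on $\bH(\A_K)$ with the following properties:
\begin{itemize}
\item it is supported in degree $0$;
\item $\varphi_{u'}$ is a cusp form (in one factor, in the twisted case);
\item $\varphi_u$ is supported on regular elliptic elements, and its orbital integrals are constant on stable classes.
\end{itemize}
Then $R(\varphi)\sigma$ maps $L^2(\bH(K)\Xi\backslash\bH(\A_K))$ into a space of cusp forms of fixed level, which is finite-dimensional (\cite{Har1}).
Its trace $I(\varphi)$ is the sum, over regular elliptic $\sigma$-conjugacy classes in $\bH(K)$, of volumes times $\sigma$-orbital integrals.

\textit{Step 2: the geometric side.}
Let $a\in\fc(K)$ be regular, and elliptic at $u$.
The fiber $X_a\subset\bH$ of $\chi$ or $\chi'$ is homogeneous under $\sigma$-conjugation.
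Its stabilizers are canonically isomorphic to a $K$-torus $T_a$ which depends only on $a$.
Over $K$ and over each $K_w$, the set $H^1$ of $\bH$ is trivial (Bruhat--Tits and \cite{Har2}).
Over each of these fields, $X_a$ therefore has a point if and only if its obstruction class in $H^2(T_a)$ vanishes, and then the rational classes form a torsor under $H^1(T_a)$.

The torus $T_a$ is an extension of an induced torus by a torus which is anisotropic at $u$.
By Tate--Nakayama duality, $H^2(K,T_a)$ therefore satisfies the Hasse principle, and the map
\[
H^1(K,T_a)\to\bigoplus_{w\ne u}H^1(K_w,T_a)
\]
is surjective with finite kernel.
Write $\SO_a(\varphi_w)$ for the sum of the $\sigma$-orbital integrals over the classes in $X_a(K_w)$.
We obtain
\[
I(\varphi)=\sum_a c(a)\prod_w\SO_a(\varphi_w).\tag{$\ast$}
\]
Here $c(a)>0$ is the volume of $T_a(K)\Xi\backslash T_a(\A_K)$, times the order of the above kernel, divided by $\#H^1(K_u,T_a)$.
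It is the same for both choices of $\bH$.

Dividing an invariant volume form of $\bH$ by one of $T_a$, or by a volume form of $\fc$ at $a$, gives two invariant volume forms on $X_a$.
They differ by an element of $K^\times$.
The first computes $\SO_a(\varphi_w)$, and the second computes the density at $a$ of the direct image of $\varphi_w$.
So matching measures satisfy $\SO_a(\varphi'_w)=|\kappa(a)|_w\SO_a(\varphi_w)$, with $\kappa(a)\in K^\times$ independent of $w$.
By the product formula, $I(\varphi)=I(\varphi')$ whenever $\varphi$ and $\varphi'$ match at all places.

\textit{Step 3: the test measures.}
Let $\e$ be the central idempotent cutting out the $\pi_1$ with $\cK(\pi_1)\cap P_{F'}=\cK(\pi)\cap P_{F'}$.
Then $\e f$ is a nonzero self-adjoint idempotent, so its value at $1$ is positive.
We put $\varphi_v=f$ and $\varphi'_v=f'$.
At a place split in $K'$, a tensor product of measures matches their convolution, so every $\varphi_w$ is matched by some $\varphi'_w$.
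Let $\varphi_{u'}$ be the idempotent of a cuspidal representation of the reductive quotient of $\G(\cO_{u'})$.

By Lemma \ref{lem:germ} and weak approximation, we can find $\delta\in\G(K')$ such that $a_0=\chi'(\delta)$ is regular and has the following properties:
it is elliptic at $u$, the numbers $\SO_{a_0}(\e f)$ and $\SO_{a_0}(\varphi_{u'})$ are nonzero, and $a_0\in\chi(\G(K_w))$ at all places where $\G$ is not quasi-split.
(At these finitely many places, approximate suitable elements of $T_w(K'\otimes K_w)$ for maximal $K_w$-tori $T_w$.)
At a quasi-split place, $a_0\in\chi(\G(K_w))$ holds automatically.
Indeed $a_0$ comes from an elliptic class of a Levi subgroup, for which the obstruction lies in $H^2$ of an anisotropic torus.

Let $S\ni v,u,u'$ be a finite set of places outside which $\G$ and $K'$ are unramified and $\delta$ is integral.
Outside $S$ we take the unit elements, which match by Lemma \ref{lem:tame}.
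The maps $\chi$ and $\chi'$ are submersive over $a_0$.
So for $w\in S\smallsetminus\{v,u'\}$ there are matching nonnegative $\varphi_w,\varphi'_w$ whose direct image is supported near $a_0$ and has positive density at $a_0$.
At $u$ we take the sum of one such measure for each rational class, all with the same direct image.
The conditions of Step 1 then hold.
As $\fc(K)$ is discrete in $\fc(\A_K)$, we can shrink the support at $u$ so that only $a_0$ contributes to $(\ast)$ for $\e f\otimes\varphi^v$.
Thus $I(\e f\otimes\varphi^v)\ne0$.

\textit{Step 4: the spectral side.}
Let $\mathcal H$ be the spherical Hecke algebra of $\G$ at the places of $K'$ above the places $w\notin S$ which split completely in $L$.
It acts on cusp forms over $K'$, and through the convolution map $h\mapsto h^\flat$ on cusp forms over $K$.
It is graded by the degree, and the degrees of invertible central elements form a subgroup of finite index.
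Hence two characters of $\mathcal H$ which agree on the degree-zero part $\mathcal H^0$ differ by a character of the grading group.

Suppose that two cuspidal representations, each over $K$ or $K'$, give the same character of $\mathcal H^0$.
Restrict their global parameters to the Galois group of $L$, and compose with an irreducible representation of $\widehat G$.
By (P2) and the Chebotarev theorem, the results have the same trace up to a twist by a character of the constant field.
As $L/K'$ is tame above $v$, the two local parameters at $v$ have the same kernel on $P_{F'}$.

Only finitely many cuspidal representations occur at the levels of $\varphi$ and $\varphi'$.
So some $h\in\mathcal H^0$ acts by $1$ on those whose kernel on $P_{F'}$ is $\cK(\pi)\cap P_{F'}$, and by $0$ on the others.
Then
\[
I(\varphi'*h)=I(\varphi*h^\flat)=I(\e f\otimes\varphi^v)\ne0 .
\]
Hence $\varphi'*h$ is nonzero on some cuspidal representation over $K'$.
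We take $\Pi$ to be its component at $v$.
\end{proof}

\begin{cor}\label{cor:tame}
Let $E/F$ be a tame Galois extension with ramification index $e$.
For every irreducible $\pi$ there is an irreducible representation $\Pi$ of $G(E)$ with $\cK(\Pi)=\cK(\pi)$ and $\depth(\Pi)=e\depth(\pi)$.
In particular $\depth(\phi_\Pi)=e\depth(\phi_\pi)$.
\end{cor}

\begin{proof}
Let $r=\depth(\pi)$.
If $r>0$, take $(x,m,X)$ as in Lemma \ref{lem:type} (1).
If $r=0$, take $X=0$ and $m$ small.
Apply Lemma \ref{lem:tame} and Theorem \ref{thm:lift} along a tower of cyclic extensions of prime degree.
This gives $\Pi$ containing $(G(E)_{x,m},\psi_X)$ with $\cK(\Pi)=\cK(\pi)$, so $\depth(\Pi)\le er$.
If $r>0$ and $|X'-X|_x<m$, then $|X'|_y=|X|_y$ for $y$ near $x$, and $r_E(X')=r$ by convexity.
Lemma \ref{lem:type} (2) now gives $\depth(\Pi)\ge er$.
\end{proof}

We refer to the replacement of $(F,\pi)$ by $(E,\Pi)$ as a \textit{tame base change}.

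\section{Moy--Prasad types over wildly ramified extensions}\label{sec:wild}

In this section $G$ is split, and $E/F$ is totally wild of degree $e$, with Galois group $\Gamma$ and invariants $b,d,\iota$ as in Section \ref{subsec:ram}.

\subsection{A lemma on graded Lie algebras}
In this subsection we work over $\bar k$.
A real cocharacter $\lambda$ of a maximal torus of $G$ defines on every representation $V$ a filtration $\Fil^jV=\bigoplus_{\mu(\lambda)\ge j}V_\mu$.
Let $N>1$ be a power of $p$, and $\theta\colon\mu_N\to T$ a homomorphism of group schemes.
Let $G_0$ be the identity component of its centralizer.
Put
\[
\Sigma:=\operatorname{Spec}\bar k[\zeta]/(\zeta-1)^{N/p+1}\subset\mu_N .
\]
This subscheme is stable under inversion, and lies in no proper subgroup scheme of $\mu_N$.

\begin{lem}\label{lem:graded}
Let $\bar X\in\g^*$ be an eigenvector of $\mu_N$, and let $\delta>\beta\ge0$.
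Suppose that $\bar X\in\Fil^\delta\g^*$, and that $\theta(\zeta)\Fil^jV\subset\Fil^{j-\beta}V\otimes\bar k[\Sigma]$ for all $V$ and $j$.
Then $0$ lies in the closure of $G_0\bar X$.
\end{lem}

\begin{proof}
We argue by induction on $\dim G$.
If $G$ is a torus, then $\bar X=0$.

Suppose that $\lim_{z\to0}\nu(z)\bar X$ exists for a cocharacter $\nu$ of $G_0$ which is not central in $G$.
We may assume that $\nu$ takes values in $T$.
The filtrations conjugate to $\Fil$ form a flag variety, and the hypotheses are closed $G_0$-invariant conditions on the pair $(\bar X,\Fil)$.
So we may replace this pair by its limit under $\nu$.
Then $\Fil$ comes from the Levi subgroup $M=Z_G(\nu)$, and $\bar X\in\mathfrak m^*$.
Every representation of $M$ is a subquotient of one of $G$, so the hypotheses hold for $M$.
We conclude by induction.

We may thus assume that there is no such $\nu$.
By the Hilbert--Mumford criterion, $\bar X$ is a stable vector for $G_0/Z$ in its eigenspace $U\subset\g^*$, where $Z$ is the center of $G$.
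We claim that $\bar X$ lies in the open cone
\[
U^\circ:=\{Y\in U\mid \text{$Y$ vanishes on $\operatorname{Lie}B$ for only finitely many Borel subgroups $B$}\}.
\]

We first show that $U^\circ$ meets the null cone, following \cite{RLYG,FR}.
The group $G_0$ and the space $U$ are defined over $\Z$.
A lift $X$ of $\bar X$ to characteristic zero is stable, because flag varieties are proper.
In characteristic zero we pass to the adjoint group, and identify $\g^*$ with $\g$.
Let $\zeta_0$ be a primitive $N$-th root of unity, and write $\theta(\zeta_0)X=\xi X$.
By \cite{Vin}, $X$ is semisimple.
The automorphism $\theta(\zeta_0)$ has no nonzero fixed vector in the centralizer of $X$, so this centralizer is the Lie algebra of a maximal torus $T'$.
Since $\xi X$ is conjugate to $X$, Kostant's section shows that a conjugate of $\rho^\vee(\xi)$ also multiplies $X$ by $\xi$.
This conjugate lies in $\theta(\zeta_0)T'$, which is a single $T'$-conjugacy class.
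Hence $\theta(\zeta_0)=\rho^\vee(\xi)$ for a suitable base of the roots of $T$.

Thus, over $\bar k$, the space $U$ contains $Y_0=\sum_{\alpha\text{ simple}}Y_\alpha$ with $0\ne Y_\alpha\in\g^*_\alpha$.
This element lies in the null cone.
All its conjugates under the positive Borel subgroup $B$ are nonzero on each negative simple root space.
By the Bruhat decomposition, $B$ is the only Borel subgroup on whose Lie algebra $Y_0$ vanishes.
So $Y_0\in U^\circ$.

Next, the null cone is a finite union of sets $G_0U_{\nu>0}$, where $U_{\nu>0}$ is the sum of the positive weight spaces of $\nu\in X_*(T)$.
Each is the special fiber of the image of a proper morphism from an irreducible scheme over the Witt ring of $\bar k$.
In characteristic zero the null cone has finitely many orbits (\cite{Vin}).
So over $\bar k$ it has dimension at most $\dim G_0/Z$, which is the dimension of the general fiber of $\kappa\colon U\to U/\!/G_0$.
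It follows that $\kappa$ is equidimensional, and hence open, as its target is normal.
Then $\kappa(U^\circ)$ is an open cone containing the vertex, so it is all of $U/\!/G_0$.
The fiber through the stable vector $\bar X$ is a single orbit, which proves the claim.

Now choose a Borel subgroup $B'$ for which $\lambda$ is dominant.
If a simple root $\alpha$ had $\alpha(\lambda)<\delta$, then $\bar X$ would vanish on the Lie algebra of the corresponding minimal parabolic subgroup, contrary to the claim.
So $\alpha(\lambda)>\beta$ for all simple roots.
Take a Weyl module $V$ whose highest weight line has scheme-theoretic stabilizer $B'$.
This line equals both $\Fil^jV$ and $\Fil^{j-\beta}V$ for some $j$.
Hence $\theta(\Sigma)\subset B'$, and so $\theta(\mu_N)\subset B'$.
Being diagonalizable, $\theta(\mu_N)$ lies in a maximal torus of $B'$, and this torus is contained in $G_0$.
As $\bar X$ vanishes on $\operatorname{Lie}B'$, a regular dominant cocharacter of this torus contracts $\bar X$ to $0$.
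\end{proof}

\subsection{Divided differences}
Choose a uniformizer $\varpi$ of $E$ with $t/\varpi^e\equiv1\bmod\varpi$.

\begin{lem}\label{lem:diff}
For $0\le i\le e/p$ there is $D_i=\sum_\sigma c_\sigma\sigma\in E[\Gamma]$ with all $\ord(c_\sigma)\ge-b/p$ and
\[
D_i(\varpi^m)\equiv\tbinom mi\varpi^m\bmod\varpi^{m+1}\qquad(m\in\Z).
\]
\end{lem}

\begin{proof}
Let $\Gamma'$ be a subgroup of order $p$ of the last ramification group.
Take a set of representatives of $\Gamma/\Gamma'$ together with one more element, and choose distinct $\sigma_0,\dots,\sigma_i$ in this set.
Put
\[
D_i=\varpi^i\sum_{j}\prod_{l\ne j}(\sigma_j\varpi-\sigma_l\varpi)^{-1}\sigma_j .
\]
The $i$-th divided difference of $z^m$ is a homogeneous Laurent polynomial over $\Z$ in the nodes.
Its value is $\binom mi\varpi^{m-i}$ when all the nodes equal $\varpi$.
This gives the congruence.

The $j$-th coefficient has valuation $-\sum_{l\ne j}\iota(\sigma_j^{-1}\sigma_l)$.
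The function $\iota$ is constant on each nontrivial coset of $\Gamma'$.
So this sum is at most $\frac1p\bigl(d-(p-1)\iota_{\max}\bigr)+\iota_{\max}=b/p$.
\end{proof}

\subsection{Computation of the loss of depth}

\begin{prop}\label{prop:loss}
There is a constant $C$, depending only on the root datum of $G$, with the following property.
Let $X\in\g^*(F)$ satisfy $|X|_x=r_F(X)=r$ at a rational point $x$.
If $X'\in\g^*(E)$ and $|X'-X|_x\le r-Cb$, then $r_E(X')\ge r-b/p$.
\end{prop}

\begin{proof}
Suppose that $|X'|_y\le r-\delta$ for some $y\in\cB(G,E)$ and some $\delta$ with $b/p<\delta\le b$.
On an apartment containing $x$ and $y$, the function $|X'|_{(-)}$ is a maximum of affine functions whose gradients are roots or zero.
By Hoffman's bound for systems of linear inequalities (\cite{Hof}), we can choose $y$ so that $|\alpha(y-x)|\le C_0\delta$ for all roots $\alpha$, where $C_0$ depends only on the root system.
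With $C=C_0+1$ we get $|X|_y\le r-\delta$.
As $X$ is $\Gamma$-invariant, we may now replace $y$ by a $\Gamma$-fixed point with $|X|_y\le r-\delta$.

We may assume that $x\in X_*(T)\otimes\Q$.
After a tame extension of $F$ and a rescaling of $\ord$, we may also assume that $Nx\in X_*(T)$ for a power $N\ge e$ of $p$.
Let $\theta$ be the restriction of $Nx$ to $\mu_N$.
Then $G_0$ is the reductive quotient at $x$.

Let $V$ be a representation of $G$ over $k$, with a basis of weight vectors $v_\mu$.
Each point $z$ of the extended building defines an additive norm $\ord_z$ on $V\otimes E$, equivariantly for $G(E)$ and $\Gamma$.
On the standard apartment it is given by $\ord_z(\sum u_\mu v_\mu)=\min(\ord u_\mu+\mu(z))$.
For $u=\sum u_\mu v_\mu$ with $\ord_x(u)=a$, let $\bar u\in V$ be the reduction of $\sum\varpi^{e(\mu(x)-a)}u_\mu v_\mu$.
Then $\bar X$ is an eigenvector of $\mu_N$.
Its eigenspace is $\g^*(F)_{x,-r}/\g^*(F)_{x,(-r)+}$ as a representation of $G_0$.

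Write $y=g(x+\lambda_0)$ with $g\in G(E)_{x,0}$.
Let $\bar g\in G(k)$ be the reduction of $\varpi^{ex}g\varpi^{-ex}$, and let $\Fil$ be the filtration defined by $\bar g\lambda_0$.
Expanding in the basis $gv_\mu$, we see that $\Fil^jV$ is spanned by the $\bar u$ with $\ord_y(u)\ge\ord_x(u)+j$.
In particular $\bar X\in\Fil^\delta\g^*$.

Take such a $u$, with $\ord_x(u)=a$, and write $\bar u=\sum\bar u_\mu v_\mu$.
For $i\le e/p$ put
\[
\bar u_i=\sum_\mu\tbinom{e(a-\mu(x))}{i}\bar u_\mu v_\mu .
\]
By Lemma \ref{lem:diff}, either $\bar u_i=0$, or $\ord_x(D_iu)=a$ and $\bar u_i=\overline{D_iu}$.
As $y$ is fixed by $\Gamma$, we have $\ord_y(D_iu)\ge\ord_y(u)-b/p$.
Hence $\bar u_i\in\Fil^{j-b/p}V$.
On $\Sigma$ we have $(\zeta^{N/e}-1)^i=0$ for $i>e/p$, so the binomial theorem gives
\[
\theta(\zeta)^{-1}\bar u=\zeta^{-Na}\sum_{i\le e/p}(\zeta^{N/e}-1)^i\,\bar u_i .
\]
Thus Lemma \ref{lem:graded} applies with $\beta=b/p$, and $\bar X$ is unstable under $G_0$.
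Moving $x$ along a destabilizing cocharacter, over an unramified extension $F_1$ of $F$, we get $r_{F_1}(X)<r$.
This contradicts $r_{F_1}(X)=r_F(X)$.
\end{proof}

\begin{thm}\label{thm:wild}
Let $G$ be split with $G_\der$ simply connected.
There is $\varepsilon\in(0,\frac12]$, depending only on $p$ and the root datum, with the following property.
If $\pi$ is irreducible of depth $r$ and $b\le\varepsilon r$, then there is an irreducible representation $\Pi$ of $G(E)$ with
\[
\cK(\Pi)=\cK(\pi)\cap P_E,\qquad\depth(\Pi)\ge e(r-b/p-d)=\Psi_{E/F}(r-b/p).
\]
\end{thm}

\begin{proof}
Put $m=3r/4$ and $R=r+1$.
As $b\ge1$, for small $\varepsilon$ we have
\[
m-1>r/2,\qquad 2m>R+(2p+5)b,\qquad m+1\le r-Cb .
\]
By Lemma \ref{lem:type} (1), $\pi$ contains some $(G(F)_{x,m-1},\psi_X)$, where $x$ is a rational point of the closed fundamental alcove and $|X|_x=r_F(X)=r$.
So $\pi$ contains $(G(F)_{o,m},\psi_X)$, and $|X|_o\le R$.

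Take a tower $F=F_0\subset F_1\subset\dots\subset E$ of cyclic extensions of degree $p$, and put $d_i=d(F_i/F)\le b$.
Measured with $\ord$, the break of $F_{i+1}/F_i$ is at most $b$.
Normalizing the level of $\psi\circ\tr_{F_i/F}$ multiplies $X$ by an element of valuation $d_i$.
Hence Proposition \ref{prop:wildmatch} applies to $F_{i+1}/F_i$ with $(m-d_i,R-d_i)$ in place of $(m,R)$.

By repeated use of Theorem \ref{thm:lift}, we get $\Pi$ with the required kernel which contains $(G(E)_{o,m-d},\psi_X)$.
The element $X'$ given by Lemma \ref{lem:type} (2) satisfies $|X'-X|_x\le m+1$.
By Proposition \ref{prop:loss}, we conclude that $\depth(\Pi)/e+d\ge r_E(X')\ge r-b/p$.
\end{proof}

\section{Depth bounds for the local Langlands correspondence}\label{sec:depth}

\subsection{Reduction to split groups}\label{subsec:red}
A tame group $G$ is the quotient of a tame quasi-trivial group $G_1$ by a central torus (a flasque resolution, \cite{CT}).
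As this torus is tame, $G_1(F)_{x,r+}\to G(F)_{x,r+}$ is surjective for $r\ge0$.
Moreover $\widehat G\to\widehat G_1$ is injective.
So passing to an irreducible constituent of the pullback of $\pi$ changes neither depth.
By Corollary \ref{cor:tame} we can then make $G_1$ split.
Hence, until the end of Section \ref{subsec:general}, we assume that $G$ is split and that $G_\der$ is simply connected.

\subsection{Automorphisms of the local field}

\begin{prop}\label{prop:upper}
We have $\depth(\phi_\pi)\le\depth(\pi)$.
\end{prop}

\begin{proof}
Suppose that $s=\depth(\phi_\pi)>r=\depth(\pi)$.
After a tame base change, $\cK(\pi)=P_E$ for a totally wild extension $E/F$ with largest break $s$.
Let $E_1$ be the fixed field of the last ramification group.
After another tame base change, there is an integer $u<s$ which exceeds $r+1$ and all the breaks of $E_1/F$.

Let $k'/k$ be finite and $z\in k'$.
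Let $\tau_z$ be the $k'$-automorphism $t\mapsto t(1+zt^u)$ of $F'=k'(\!(t)\!)$.
By the Cartan decomposition, $\tau_z$ preserves every double coset of $G(F')_{o,u}$.
So it fixes every irreducible representation of depth $r$, in particular a tame base change of $\pi$ to $F'$.
By (P1), the extensions of $\tau_z$ to the separable closure normalize $P_E$.
They therefore preserve $E\bar k$, which is the maximal $p$-extension of $F\bar k$ fixed by $P_E$.
Hence every extension of $\tau_z$ to a $\bar k$-automorphism of $E_1\bar k$ preserves the finite group of Artin--Schreier classes which defines $E\bar k/E_1\bar k$.

Let $\varpi$ be a uniformizer of $E_1$, and write $t=P(\varpi)$ with $P$ a power series over $k$.
By Weierstrass preparation, $P(\varpi(1+y))/t-1$ is a unit times $\prod_\sigma\bigl(y-(\sigma\varpi/\varpi-1)\bigr)$, with $\sigma$ running over $\Gal(E_1/F)$.
Put $u_1=\Psi_{E_1/F}(u)$.
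Since $u$ exceeds the breaks of $E_1/F$, Hensel's lemma gives an extension of $\tau_z$ of the form
\[
\varpi\mapsto\varpi(1+cz\varpi^{u_1}+\cdots)\in k[z][\![\varpi]\!],\qquad c\in k^\times .
\]
Take a nonzero class in the above finite group.
It has a representative $f$ with a pole of order $m=\Psi_{E_1/F}(s)>u_1$, and $m$ is prime to $p$.
Then $\tau_zf-f=\sum_{j\le m-u_1}f_j(z)\varpi^{-j}$, where the $f_j$ are polynomials and $f_{m-u_1}=c'z$ with $c'\ne0$.

Write $m-u_1=p^in$ with $p\nmid n$.
The reduced representative of the class of $\tau_zf-f$ has coefficient $\sum_{l\le i}f_{p^ln}(z)^{1/p^l}$ at $\varpi^{-n}$.
The $p^i$-th power of this coefficient is $c'z$ plus a polynomial in $z^p$.
So it takes infinitely many values as $z$ runs over $\bar k$, which is a contradiction.
\end{proof}

\subsection{Representations with tame parameters}

\begin{prop}\label{prop:zero}
If $\phi_\pi$ is tame, then $\pi$ has depth zero.
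\end{prop}

As in \cite{GHS}, we use that the tame geometric fundamental group of $\mathbb G_m$ is procyclic.
We produce the necessary automorphic forms from an Euler characteristic, in the spirit of \cite{Gro}.
Thus we need neither purity of $\phi_\pi$ nor compact induction.

Let $G$ be simply connected and almost simple of rank $l$.
Put $K=k(t)$ and $\Lambda=G(k[t,t^{-1}])$.
Let $\cB^+$ and $\cB^-$ be the buildings of $G$ over $F$ and over $k(\!(t^{-1})\!)$.
Let $I^\pm$ be the pro-$p$ radicals of the standard pair of opposite Iwahori subgroups, and put $\Gamma^\pm=\Lambda\cap I^\pm$.
By strong approximation, $\Lambda$ is dense in $G(F)$, and $\Lambda\cap N(K)$ is dense in $N(F)$ for the unipotent radical $N$ of any parabolic $K$-subgroup.

We recall the Birkhoff decomposition (see \cite{Abr}).
The standard apartment is a strict fundamental domain for $\Gamma^+$ on $\cB^-$.
Identify the two standard apartments by opposition, and let $C$ be the fundamental chamber.
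The stabilizer in $\Gamma^+$ of a facet $\tau$ is the finite $p$-group generated by the affine root groups whose roots are positive on $C$ and nonpositive on $\tau$.
It is trivial only for $\tau=C$, and it lies in the unipotent radical of a Borel subgroup.
The same holds with the signs exchanged.

Let $\St$ be the reduced top homology of the Tits building of $G$ over $K$.
The following is a variant of results of Serre and Quillen (see \cite{Gra}).

\begin{lem}\label{lem:St}
The $\C[\Gamma^+]$-module $\St$ is free of rank one.
\end{lem}

\begin{proof}
Let $\cB'\subset\cB^-$ be the subcomplex of facets with nontrivial stabilizer.
Its complement is one free orbit of chambers, so $\widetilde H_{l-1}(\cB')\cong\C[\Gamma^+]$.
Let $\mathcal U$ be the poset of nontrivial finite subgroups of $\Gamma^+$.
Consider the relation ``$U$ fixes $\tau$'' between $\mathcal U$ and $\cB'$, and the relation ``$U\subset Q$'' between $\mathcal U$ and the proper parabolic $K$-subgroups.
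By Quillen's fiber lemma (\cite[Section 1]{Qui}), it suffices to show that all fibers of both relations are contractible.

For the first relation, the fibers are nonempty convex sets or posets with a maximum.
Each $U$ lies in the unipotent radical of a Borel $K$-subgroup, and hence in no Borel subgroup opposite to it.
So its fixed set in the Tits building is contractible (\cite[Th\'eor\`eme 2.1]{Ser}).

Finally fix $Q$, with unipotent radical $N$.
The poset of nontrivial finite subgroups of $\Gamma^+\cap Q$ is homotopy equivalent to that of the nontrivial locally finite ones, because the finite subgroups of a locally finite group form a directed set.
The latter poset is contracted by $U\subset U(\Gamma^+\cap N)\supset\Gamma^+\cap N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
\textit{Step 1: reductions.}
We use induction on the semisimple rank, for all $k$ at once.
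Suppose that the assertion holds for $G_\der$.
Then $\pi$ has a vector fixed by some $G_\der(F)_{x,0+}$.
So $\pi=\pi_0\otimes\omega$, where $\pi_0$ has depth zero and $\omega$ is a character of $(G/G_\der)(F)$.
By Proposition \ref{prop:upper} the parameter of $\pi_0$ is tame.
Hence $\omega$ is tame, and $\pi$ has depth zero.
We may therefore assume that $G$ is simply connected and almost simple.

Suppose that there is a counterexample, of depth $r>0$.
After an unramified base change, $T(k)$ contains a regular element $s$ of prime order $\ell_0$.
Let $\e$ be the central idempotent cutting out the representations with tame parameter and depth in $(0,r]$.
Parabolic induction preserves depth (\cite{MP2}), so these representations are all supercuspidal by induction.
Put $J=G(F)_{o,u}$ with $u>r+1$, and
\[
\cP:=\e\, C_c(G(F)/J).
\]
This is a nonzero finite direct sum of supercuspidal representations.
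The decomposition by depth holds over $\Z[1/p]$ (\cite[Appendice A]{Dat}).
So by (P3), $\cP$ has the integral form $\cP_\cO=\e\,C_c(G(F)/J,\cO)$ over the ring of integers $\cO$ of any finite extension of $\Q_\ell(\sqrt q)$, for every $\ell\ne p$.

\textit{Step 2: the coinvariants of $\cP$ under $T(k)\Gamma^-$ are nonzero.}
For a face $\tau$ of $C$, let $G_\tau\subset G(F)$ be the parahoric subgroup.
Let $\cP_\tau$ be the space of vectors fixed by its congruence subgroup $G_{\tau,R+}$, for a large integer $R$.
The integral form of $\cP_\tau$ is a summand of a permutation module of $G_\tau/G_{\tau,R+}$ whose stabilizers are $p$-groups, so it is projective.
As this holds for all $\ell\ne p$, the character of $\cP_\tau$ is supported on $p$-elements.
It is therefore a linear combination of characters induced from $I^+$.

By \cite[Theorem II.3.1]{SS}, $\cP$ has a resolution by the representations compactly induced from the $\cP_\tau$.
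Since $\Lambda$ is dense, their restrictions to $\Lambda$ are induced from $\Lambda_\tau=\Lambda\cap G_\tau$.
By Lemma \ref{lem:St} and the previous paragraph, $H_*(\Lambda_\tau,\cP_\tau\otimes\St)$ is concentrated in degree $0$ and has dimension $\dim\cP_\tau/[G_\tau:I^+]$.
Hence, if $I^+$ has volume one,
\[
\sum_i(-1)^i\dim H_i(\Lambda,\cP\otimes\St)=\sum_\tau(-1)^{\dim\tau}\frac{\dim\cP_\tau}{\operatorname{vol}(G_\tau)} .
\]
The right-hand side is the value of the trace $f\mapsto f(1)$ on the class of the projective module $\cP$.
It equals $(\e\,\e_J)(1)>0$, where $\e_J$ is the idempotent of $J$.

Let $Q$ be a proper parabolic $K$-subgroup with unipotent radical $N$.
The group $\Lambda\cap N$ is locally finite and dense in $N(F)$, so $H_*(\Lambda\cap N,\cP)=0$ by supercuspidality.
Thus $H_*(\Lambda\cap Q,\cP)=0$.
The chain complex of the Tits building now gives $H_{*+l}(\Lambda,\cP)\cong H_*(\Lambda,\cP\otimes\St)\ne0$.

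The group $\Lambda$ acts on $\cB^-$ with a chamber as fundamental domain.
The stabilizers of its faces contain $T(k)\Gamma^-$.
They are discrete in $G(F)$, so they have no higher homology with coefficients in $\cP$.
Therefore $\cP_{T(k)\Gamma^-}\ne0$.
We fix an irreducible $\pi_1\subset\cP$ with $(\pi_1)_{T(k)\Gamma^-}\ne0$.

\textit{Step 3: $s$ acts nontrivially on $(\pi_1)_{\Gamma^-}$.}
Take $\ell=\ell_0$ and $\cO$ large enough.
Let $\mathcal C$ be the class of admissible $G(F)$-stable $\cO$-lattices in finite direct sums of constituents of $\cP$.
Put $\widetilde\Gamma=\langle s\rangle\Gamma^-$, and let $M\in\mathcal C$.

We claim that the Tate cohomology $\widehat H^*(\langle s\rangle,M)$ vanishes.
Let $x\in M$ represent a class.
There are $s$-stable compact open subgroups $N_1\subset N_0$ of the standard maximal unipotent subgroup such that $x\in M^{N_1}$ and $\e_{N_0}x=0$.
As $s$ is regular, it permutes the nontrivial cosets in $N_0/N_1$ freely.
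So on $M^{N_1}$ we have $[N_0:N_1]\e_{N_0}=1+\sum_is^iAs^{-i}$ for some endomorphism $A$.
The last sum acts by zero on Tate cohomology, which proves the claim.

The stabilizer in $\widetilde\Gamma$ of a facet of $\cB^+$ is finite, with a Sylow $\ell$-subgroup conjugate to $\langle s\rangle$.
Hence $H_i(\widetilde\Gamma,M)=0$ for $i>l$.
Next, $x\mapsto(g\mapsto\e_Jg^{-1}x)$ maps $M$ to $\cP_\cO\otimes M^J$, since supercuspidal coefficients have compact support.
This map is injective modulo the maximal ideal of $\cO$, because every nonzero representation of depth at most $r$ has nonzero $J$-fixed vectors.
So its cokernel belongs to $\mathcal C$.
The stabilizers of $\widetilde\Gamma$ on $G(F)/J$ are finite $p$-groups, so $\cP_\cO$ has no higher homology.
By dimension shifting, $H_1(\widetilde\Gamma,M)=0$.
Hence its quotient $H_1(\langle s\rangle,M_{\Gamma^-})$ vanishes.

Now let $M$ be a lattice in $\pi_1$.
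It is a quotient of a finite sum of copies of $\cP_\cO$.
The module $(\cP_\cO)_{\Gamma^-}$ is a summand of the free module $C_c(\Gamma^-\backslash G(F)/J,\cO)$ and consists of cusp forms, so it has finite rank (\cite{Har1}).
Thus $M_{\Gamma^-}$ is finitely generated, and it has positive rank by Step 2.
If $s$ acted trivially on $(\pi_1)_{\Gamma^-}$, the Herbrand quotient of $M_{\Gamma^-}$ would exceed $1$.
This contradicts the vanishing of $H_1$.

\textit{Step 4: conclusion.}
By Steps 2 and 3, both the trivial character and a nontrivial character of $T(k)$ occur in the space of $\Gamma^-$-invariant functionals on $\pi_1$.
By strong approximation, each such character $\vartheta$ gives a cuspidal automorphic representation over $K$.
It has component $\pi_1$ at $t=0$, it is unramified on $\mathbb G_m$, and at $\infty$ it contains the character $\vartheta$ of the Iwahori subgroup.
By \cite{MP2} and (P1), its local parameter at $\infty$ is tame, and is unramified if and only if $\vartheta=1$.

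By (P2), the global parameter factors through the tame fundamental group of $\mathbb G_m$.
In this group, the inertia groups at $0$ and at $\infty$ have the same image.
So $\phi_{\pi_1}$ is unramified if and only if $\vartheta=1$.
As both cases occur, we have a contradiction.
\end{proof}

\subsection{Depth bounds: general case}\label{subsec:general}

\begin{thm}\label{thm:main}
For every tamely ramified connected reductive group $G$ over $F$ and every irreducible representation $\pi$ of $G(F)$, we have
\[
\depth(\phi_\pi)\le\depth(\pi)\le\Bigl(1+\frac1p\Bigr)\depth(\phi_\pi).
\]
\end{thm}

\begin{proof}
By Section \ref{subsec:red} and Proposition \ref{prop:upper}, it remains to prove the second inequality for split $G$ with $G_\der$ simply connected.
We fix the root datum and $p$, and take $\varepsilon$ as in Theorem \ref{thm:wild}.

We first show that $\depth(\phi_\pi)>\varepsilon\depth(\pi)$ whenever $\pi$ has positive depth.
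By Proposition \ref{prop:zero}, $\phi_\pi$ is not tame.
After a tame base change, $\cK(\pi)=P_E$ for a totally wild $E/F$ with $b=\depth(\phi_\pi)$.
If $b\le\varepsilon\depth(\pi)$, then Theorem \ref{thm:wild} gives a representation of $G(E)$ of positive depth with tame parameter.
This contradicts Proposition \ref{prop:zero}.

Hence the supremum $c$ of $\depth(\pi)/\depth(\phi_\pi)$, taken over all $k$ and all $\pi$ of positive depth, is finite.
Choose $\pi_i$ of depth $r_i$, with parameter of depth $s_i\le r_i$, such that $r_i/s_i\to c$.
After tame base changes, we may assume that $s_i\to\infty$ and that the $i$-th residue field contains $\F_{p^i}$.
Choose positive integers $b_i$ prime to $p$ with $b_i/s_i\to\varepsilon/2$.
The equation $y^{p^i}-y=t^{-b_i}$ defines a totally wild extension of degree $p^i$, with the single break $b_i$ and with $d_i=b_i(1-p^{-i})$.

For large $i$, Theorem \ref{thm:wild} gives a representation $\Pi_i$ over this extension with
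\[
\depth(\phi_{\Pi_i})=p^i(s_i-d_i),\qquad\depth(\Pi_i)\ge p^i(r_i-b_i/p-d_i).
\]
By the definition of $c$, we have $r_i-b_i/p-d_i\le c(s_i-d_i)$.
Dividing by $s_i$ and letting $i\to\infty$, we get
\[
c-\Bigl(1+\frac1p\Bigr)\frac\varepsilon2\le c-c\,\frac\varepsilon2 .
\]
Therefore $c\le1+\frac1p$.
\end{proof}

\subsection{Optimality, and $p$-adic fields}

\begin{prop}\label{prop:sharp}
For every $p$, each bound in Theorem \ref{thm:main} is attained in positive depth.
\end{prop}

\begin{proof}
The first bound is attained for $\GL_1$.
For the second, let $\widetilde\pi$ be a simple supercuspidal representation of $\GL_p(F)$, and $\pi$ a constituent of its restriction to $\SL_p(F)$.
Then $\pi$ is simple supercuspidal, so it has depth $1/p$.
By (P1), $\phi_\pi$ is the projectivization of $\phi_{\widetilde\pi}$.
By Bushnell--Henniart (\cite[Sections 4 and 5]{BH}), there is a tame extension of ramification index $p+1$ over which $\phi_\pi$ cuts out an elementary abelian extension of degree $p^2$ with the single break $1$.
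Thus $\depth(\phi_\pi)=1/(p+1)$.
\end{proof}

\begin{cor}\label{cor:padic}
Fix a split reductive group $G$ over $\Z$, a finite field $k$ of characteristic $p$, and $R\ge0$.
There is $e_0$ with the following property.
For every $p$-adic field $F_0$ with residue field $k$ and absolute ramification index at least $e_0$, the inequalities of Theorem \ref{thm:main} hold for the Fargues--Scholze parameters of all irreducible representations of $G(F_0)$ of depth at most $R$.
\end{cor}

\begin{proof}
Take an integer $n>R+1$.
By \cite[Theorem B]{LH2}, the following holds when the ramification index is large.
The irreducible representations of $G(F_0)$ and of $G(k(\!(t)\!))$ with fixed vectors under the $n$-th congruence subgroup correspond under Kazhdan's isomorphism of Hecke algebras, and their parameters correspond on wild inertia under Deligne's isomorphism.

Deligne's isomorphism preserves the upper ramification filtration.
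Kazhdan's isomorphism matches the idempotents of the groups $G_{x,r+}$ for $x$ in the closed fundamental alcove and $r\le R$.
So both depths are preserved, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
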